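\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathbf N}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\vv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

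\title[Counting constellations in the Gaussian primes]{Constellations in the Gaussian primes obey the Hardy--Littlewood asymptotic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v_1,\ldots,v_k$ be distinct Gaussian integers. Tao proved that $a+rv_1,\ldots,a+rv_k$ are simultaneously prime for infinitely many pairs $a\in\Z[i]$, $r\in\Z\setminus\{0\}$. We prove the Hardy--Littlewood asymptotic formula for the number of these constellations, for every shape. We also prove the corresponding formula for almost every individual dilation $r$. More generally, we count the simultaneous prime values of any system of affine maps of full rank into fields of degree at most two whose kernels are distinct.

The argument has three parts. A concatenation estimate bounds the directional box norms of a Dirichlet convolution by the Gowers norms of its longer factor. Kai's theorem bounds the Gowers norms of the prime elements. Finally, a differenced form of Chebyshev's identity reduces the problem to such convolutions, without any Type I estimate of large level.
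\end{abstract}

\maketitle

\section{Introduction}

Green and Tao \cite{GT1} proved that there are arithmetic progressions of every length in the rational primes, and their later work with Ziegler \cite{GT2}, \cite{GTZ} gave the asymptotic number of them. The first of these results has a counterpart in the plane. A \emph{shape} is a tuple $(v_1,\ldots,v_k)$ of distinct Gaussian integers. A \emph{constellation} of that shape is a tuple $(a+rv_1,\ldots,a+rv_k)$ with $a\in\Z[i]$ and $r\in\Z\setminus\{0\}$.

\begin{theorem}[Existence of constellations \cite{Tao}]\label{tao}
For every shape, infinitely many constellations of that shape consist of Gaussian primes.
\end{theorem}

Kai, Mimura, Munemasa, Seki and Yoshino \cite{KMMSY} extended Theorem \ref{tao} to all number fields, and found the number of constellations up to a bounded factor for symmetric shapes which contain $0$ and generate the lattice. Kai \cite{Kai} obtained an asymptotic formula when the dilation $r$ runs over the whole ring of integers, so that the shape may rotate. As he points out, for $r\in\Z$ the frequency was known only up to a bounded factor. Green and Sawhney \cite[\S1.1]{GS} have announced a count for the corner $(0,1,i)$ as forthcoming work, which to our knowledge has not yet appeared. In this paper we obtain the asymptotic formula for all shapes.

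Let $\Lambda(a)=\log\Nm\fp$ if the ideal $(a)$ is a power of a prime ideal $\fp$, and $\Lambda(a)=0$ otherwise; here $\Nm$ is the norm. Let $n_\fp(r)$ be the number of classes modulo $\fp$ occupied by $rv_1,\ldots,rv_k$. We call $r$ \emph{admissible} if $n_\fp(r)<\Nm\fp$ for all $\fp$. For instance, multiples of $k!$ are admissible. For a rational prime $p$ put
$$\sigma_p(r):=\prod_{\fp\mid p}\Big(1-\frac{n_\fp(r)}{\Nm\fp}\Big)\Big(1-\frac1{\Nm\fp}\Big)^{-k}.$$
We abbreviate $\mathcal E(N):=(\log\log N)^2/\log N$.

\begin{theorem}[Counting constellations]\label{main}
Fix a shape $(v_1,\ldots,v_k)$, and let $N$ be large.
\begin{itemize}
\item[(i)] For every convex set $\Omega\subseteq[-N,N]^3\subset\mathbb C\times\R$,
$$\sum_{(a,r)\in\Omega\cap(\Z[i]\times\Z)}\ \prod_{j=1}^k\Lambda(a+rv_j)=\fS\vol(\Omega)+O(N^3\mathcal E(N)),$$
where $\fS:=(4/\pi)^k\prod_p\E_{r\in\Z/p\Z}\,\sigma_p(r)>0$.
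\item[(ii)] With $\fS(r):=(4/\pi)^k\prod_p\sigma_p(r)$, we have
$$\sum_{1\le r\le N}\Big|\sum_{|a|\le N}\prod_{j=1}^k\Lambda(a+rv_j)-\pi N^2\fS(r)\Big|^2=O(N^5\mathcal E(N)).$$
In particular, all but $O(N\mathcal E(N))$ of the admissible $r\in[1,N]$ occur as the dilation of a constellation of Gaussian primes.
\end{itemize}
\end{theorem}

We shall deduce this from a more general statement. Let $K$ be a number field of degree at most two, with ring of integers $\OO=\OO_K$, and let $c_K$ be the reciprocal of the residue of $\zeta_K$ at $1$. Thus $c_\Q=1$ and $c_{\Q(i)}=4/\pi$. Let $\fa$ be a non-zero fractional ideal. A function $f$ on the non-zero integral ideals induces a function on $\fa$ by
$$f^\fa(x):=f(x\fa^{-1}),\qquad f^\fa(0):=0.$$
This defines $\Lambda^\fa$ and $\Nm^\fa$ in particular. We also put
$$\phi_p:=\prod_{\fp\mid p}(1-1/\Nm\fp),\qquad \Lambda_p^\fa(x):=\phi_p^{-1}1_{p\nmid\Nm^\fa(x)}.$$
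The function $\Lambda_p^\fa$ is periodic modulo $p\fa$ and has mean one. The linear part of an affine map $\psi$ is denoted $\dot\psi$.

\begin{theorem}[Systems with distinct kernels]\label{linear}
For $1\le j\le t$, let $\fa_j$ be a non-zero fractional ideal of a field $K_j$ of degree at most two. Let $\psi_j:\Z^d\to\fa_j$ be affine maps such that the $\dot\psi_j$ have finite cokernels and pairwise distinct kernels, and such that the $\psi_j(0)$ have coordinates $O(N)$. Then for every convex $\Omega\subseteq[-N,N]^d$,
\begin{equation}\label{asym}
\sum_{x\in\Omega\cap\Z^d}\prod_{j=1}^t\Lambda^{\fa_j}(\psi_j(x))=\fS\vol(\Omega)+O(N^d\mathcal E(N)),
\end{equation}
where $\fS$ is the absolutely convergent product
\begin{equation}\label{series}
\fS:=\prod_{j=1}^tc_{K_j}\prod_p\sigma_p,\qquad \sigma_p:=\E_{x\in(\Z/p\Z)^d}\prod_{j=1}^t\Lambda_p^{\fa_j}(\psi_j(x)).
\end{equation}
\end{theorem}

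\begin{examples}
The maps $(a,r)\mapsto a+rv_j$ give Theorem \ref{main}(i). One may adjoin the maps $r+1$ and $\operatorname{Re}a$, and require them to be rational primes. The maps $x_j+iy_l$ count axis-parallel grids of Gaussian primes.

The system $x$, $y$, $x+y\sqrt{-n}$ recovers the theorem of Green and Sawhney \cite{GS} on primes $p^2+nq^2$, with the same error term. Achenjang and Woo \cite{AW} extended that theorem to several linear forms and one definite norm form in two variables. Theorem \ref{linear} allows any number of norm forms, definite or not, provided that their kernels differ. Equal kernels would include the twin prime problem.
\end{examples}

The method also counts some non-linear patterns, such as the constellations whose dilation is a perfect $D$-th power.

\begin{theorem}[Polynomial constellations]\label{poly}
Let $P_1=0,P_2,\ldots,P_k$ be polynomials over $\Z[i]$, where $k\ge2$, with $\deg(P_j-P_l)=D\ge1$ for all $j\ne l$. Then
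$$\sum_{a\in\Z[i]\cap[-N,N]^2}\ \sum_{1\le r\le N^{1/D}}\ \prod_{j=1}^k\Lambda(a+P_j(r))=4N^{2+1/D}\big(\fS+O(\mathcal E(N))\big),$$
where $\fS$ is given by \eqref{series} with $\psi_j(a,r)=a+P_j(r)$. If all $P_j(0)$ vanish, then $\fS>0$.
\end{theorem}

The difficulty in Theorem \ref{main} is that constellations are not controlled by any Gowers norm on $\Z[i]$. For example, let $f(x+iy)=\epsilon(x)\epsilon'(y)$ with random signs $\epsilon,\epsilon'$. All Gowers norms of $f$ are small, and yet $f(a)f(a+r)f(a+ir)f(a+r+ir)=1$ identically. One has to bound the larger \emph{box norms}, in which each difference is taken along a single line.

We do this in three stages. First, dividing by a factor $m$ turns a line of direction $v$ into one of direction $\overline mv$. As $m$ varies these lines fill out the plane, and a concatenation argument bounds the box norms of a convolution $\alpha*\beta$ by the Gowers norms of $\beta$. The use of concatenation for Type II sums in a quadratic field is due to Green and Sawhney \cite{GS}, who used it to reach the Gowers norms of the weights on the two coordinates. We also follow them in discarding, by an upper bound sieve, the range in which the two factors have nearly equal size. Second, Kai's theorem \cite{Kai} supplies the Gowers uniformity of the primes. Third, Chebyshev's identity for rough ideals expresses $\Lambda$ through convolutions whose longer factor is either $\Lambda$ or a sieve weight.

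The convolutions with a long sieve weight are Type I sums of level close to the square root, and we do not know how to evaluate them directly in a box norm. We avoid them as follows. Let $\kappa$ be a normalized average over primes of polylogarithmic size, and split $\Lambda$ into $\kappa*\Lambda$ and $\Lambda-\kappa*\Lambda$. The first piece is already a convolution. In the second piece, the difference can be moved onto the long sieve weight, which it makes Gowers uniform. Thus the Type I sums become Type II sums. Averaging over small primes is familiar from the Daboussi--K\'atai method \cite{Katai}, although its purpose here is different.

\section{The Cram\'er model}

Throughout, $N$ is large and $\LL:=\log N$. A quantity is \emph{negligible} if it is $O_A(\LL^{-A})$ for every $A$. Implied constants may depend on the fields, fractional ideals, linear parts, polynomials and directions under discussion, and on any fixed exponents. We do not claim that they are effective. We write $[H]:=\{1,\ldots,H\}$ and $e(x):=e^{2\pi ix}$.

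Each lattice $\Gamma\cong\Z^n$ has a fixed basis, with supremum norm $\|x\|$. We put $\Gamma_{\le L}:=\{x:\|x\|\le L\}$, and write $f_{\le L}:=f1_{\Gamma_{\le L}}$ for a function $f$ on $\Gamma$.

For a quadratic field, $m\mapsto\overline m$ is the non-trivial automorphism. Fix integral ideals $\fb$ representing the ideal classes, one of them being $\OO$. By the unit theorem, every non-zero integral ideal can be written as
\begin{equation}\label{balanced}
\fm=m\fb^{-1},\qquad m\in\fb,\qquad \|m\|,\|\overline m\|\ll(\Nm\fm)^{1/2},\quad\|m^{-1}\|\ll(\Nm\fm)^{-1/2}.
\end{equation}
Also, a given ideal equals $x\fa^{-1}$ for only $O(\log L)$ elements $x\in\fa_{\le L}$.

\begin{definition}[Cram\'er model]
Let $z$ be any number with
$$\frac{\LL}{2\log\LL}\le\log z\le\frac{2\LL}{\log\LL}.$$
(The latitude lets us keep the same $z$ when $N$ is multiplied by a constant.) An ideal is \emph{rough} if its norm has no prime factor below $z$. Let $\rho$ be the indicator function of the rough ideals, and put
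$$\nu:=c_z\rho,\qquad c_z:=c_K\prod_{p<z}\phi_p^{-1}.$$
Thus $\nu^\fa=c_K\prod_{p<z}\Lambda_p^\fa$. By Mertens' theorem for $K$ we have $c_z\asymp\log z$.
\end{definition}

\begin{definition}[Sieve weights]
A \emph{sieve weight} on $\fa$ is a sum of $\LL^{O(1)}$ functions of the form $w(x)\prod_{p\in\mathcal P}1_{p\nmid\Nm^\fa(x)}$. Here $\mathcal P$ is a set of primes below $z$, and $w=O(\LL^{O(1)})$ is periodic modulo $q\fa$ for some positive integer $q\le\LL^{O(1)}$.
\end{definition}

\begin{definition}[Non-degenerate systems]\label{nondeg}
Let $\psi_j:\Z^d\to\fa_j$, $1\le j\le t$, be given in coordinates by polynomials with integer coefficients. Let $A_{j,p}\subseteq(\Z/p\Z)^d$ be the set on which $p\mid\Nm^{\fa_j}(\psi_j(x))$. The system is \emph{non-degenerate} if, for all $p$ larger than a constant,
\begin{itemize}
\item[(a)] each $\psi_j(x)$ is uniform on $\fa_j/p^2\fa_j$ when $x$ is uniform modulo $p^2$;
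\item[(b)] $A_{j,p}\cap A_{l,p}$ has density $O(p^{-2})$ whenever $j\ne l$.
\end{itemize}
\end{definition}

For such a system, and for each of its subsystems, inclusion-exclusion gives
\begin{equation}\label{local}
\sigma_p=1+O(p^{-2}).
\end{equation}

\begin{lemma}\label{are-nondeg}
The systems in Theorems \ref{linear} and \ref{poly} are non-degenerate, uniformly in their constant terms.
\end{lemma}

\begin{proof}
Property (a) is clear in both cases. For (b), note that $A_{j,p}$ is the union over $\fp\mid p$ of the sets $\{\psi_j(x)\in\fp\fa_j\}$. Primes $\fp$ of degree two contribute density $p^{-2}$, so we consider only primes of degree one.

In Theorem \ref{linear}, each such set is an affine hyperplane. The linear part of its equation divides the reduction modulo $p$ of the form $F_j:=N_{K_j/\Q}\circ\dot\psi_j$. This form is irreducible over $\Q$, and its integer zeros are $\ker\dot\psi_j$. Hence $F_j$ and $F_l$ are coprime for $j\ne l$, and they remain coprime modulo all large $p$. Hyperplanes belonging to different indices are therefore not parallel, which gives (b).

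In Theorem \ref{poly}, suppose that $\fp\mid a+P_j(r)$ and $\fp'\mid a+P_l(r)$. If $\fp\ne\fp'$, this event has density $p^{-2}$ by the Chinese remainder theorem in $a$. If $\fp=\fp'$, then $r$ is one of the at most $D$ roots of $P_j-P_l$ modulo $\fp$, and the density is at most $Dp^{-2}$.
\end{proof}

We need two consequences of the fundamental lemma of the sieve, which are proved in Section \ref{sieve-sec}. In both, $0<\eps\le1/4$ is fixed, and $\mathcal B\subset\R^d$ is an axis-parallel box with all sides at least $N^\eps$. The mean of a periodic function $F$ is written $\mathbb M(F)$.

\begin{proposition}[Correlations of sieve weights]\label{corr}
Let $(\psi_j)$ satisfy Definition \ref{nondeg}(a), let $f_j$ be sieve weights on $\fa_j$, and put $F:=\prod_jf_j\circ\psi_j$. For convex $\Omega\subseteq\mathcal B$ and every $A$,
$$\sum_{x\in\Omega\cap\Z^d}F(x)=\mathbb M(F)\vol(\Omega)+O_A(\LL^{-A}\vol(\mathcal B)).$$
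\end{proposition}

\begin{proposition}[Upper bound sieve]\label{upper}
Let $(\psi_j)$ be non-degenerate. Suppose that $K_l$ is quadratic, and that $\psi_l$ is affine with finite cokernel and depends only on variables whose sides in $\mathcal B$ have length $\gg N$. Let $\fm$ be an ideal of $K_l$ of norm $O(N^{3/2})$ with at most two distinct prime factors, and let $2\le z_j\le N^{\eps/8}$. Then the number of $x\in\mathcal B\cap\Z^d$ such that
$$\psi_l(x)\in\fm\fa_l,\qquad x\bmod p\notin A_{j,p}\quad\text{for all $j$ and all $p<z_j$ with $p\nmid\Nm\fm$}$$
is $\ll\vol(\mathcal B)(\Nm\fm)^{-1}\prod_j(\log z_j)^{-1}$.
\end{proposition}

\section{Box norms, and reduction to a structure theorem}

In this section we state the uniformity estimates that we need, and deduce the theorems of the introduction from them.

\begin{definition}[Box norms]
Let $f:\Gamma\to\R$ be supported on $\Gamma_{\le L}$, where $\Gamma\cong\Z^n$. Put $\Delta_hf(x):=f(x)f(x+h)$. For finitely supported probability measures $\mu_1,\ldots,\mu_s$ on $\Gamma$, define
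$$\|f\|_{\mu_1,\ldots,\mu_s}^{2^s}:=L^{-n}\sum_{x\in\Gamma}\E\,\Delta_{h_1}\cdots\Delta_{h_s}f(x),$$
where the $h_j$ are independent and $h_j$ is the difference of two independent samples of $\mu_j$. The Gowers norm is defined by
$$\|f\|_{U^s}^{2^s}:=L^{-n(s+1)}\sum_{x,h_1,\ldots,h_s\in\Gamma}\Delta_{h_1}\cdots\Delta_{h_s}f(x).$$
The scale $L$ will always be the one at which $f$ has been truncated. We write $v[H]$ for the law of $hv$ with $h$ uniform in $[H]$. A \emph{list of directions} is a tuple $\vv=(v_1,\ldots,v_s)$ of non-zero vectors with $s\ge2$, and we put $\|f\|_{\vv,H}:=\|f\|_{v_1[H],\ldots,v_s[H]}$.
\end{definition}

These quantities are non-negative and symmetric in the measures. They obey the Gowers--Cauchy--Schwarz inequality and the triangle inequality; this follows from \cite[Appendix B]{GT2} and H\"older's inequality in $x$. Trivially
\begin{equation}\label{trivial}
\|f\|_{\mu_1,\ldots,\mu_s}^{2^s},\ \|f\|_{U^s}^{2^s}\ \ll\ \|f\|_\infty^{2^s-1}L^{-n}\sum_x|f(x)|.
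\end{equation}
If $s\ge2$ and no $\mu_j$ has an atom larger than $ZL^{-n}$, where $Z\ge1$, then
\begin{equation}\label{dominate}
\|f\|_{\mu_1,\ldots,\mu_s}\le Z^{s/2^s}\|f\|_{U^s}\le Z^{1/2}\|f\|_{U^s}.
\end{equation}
Indeed, we may replace the laws of the $h_j$, one at a time, by $ZL^{-n}$ times counting measure. At each step the coefficient of a fixed $h_j$ is non-negative, since any one of the other differences exhibits it as a sum of squares.

\begin{lemma}[Generalized von Neumann inequality]\label{gvn}
Let $f$ be as above, let $\psi:\Z^d\to\Gamma$ be affine, and let $\mu_1,\ldots,\mu_s$ be finitely supported probability measures on $\Z^d$, with $s\ge2$. Let $X\subset\Z^d$ have $O(\Theta)$ elements, of which $O(\Theta L^{-n})$ lie in any fibre of $\psi$. Suppose that $|X\triangle(X+y)|\ll\eta\Theta$ for all $y\in\sum_j\operatorname{supp}\mu_j$. Let $b_j$ be functions bounded by $1$, with $b_j$ invariant under translation by $\operatorname{supp}\mu_j$. Then, uniformly in $\xi\in\R^d$,
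$$\sum_{x\in X}e(\xi\cdot x)f(\psi(x))\prod_{j=1}^sb_j(x)\ll\Theta\big(\|f\|_{\dot\psi_*\mu_1,\ldots,\dot\psi_*\mu_s}+\eta\|f\|_\infty\big).$$
\end{lemma}

\begin{proof}
Replace $x$ in the summand by $x+y_1+\cdots+y_s$, and average over independent $y_j\sim\mu_j$. This costs $O(\eta\Theta\|f\|_\infty)$. For fixed $x$, the factor $b_j$ does not depend on $y_j$. Since $s\ge2$, the character can be shared among the $b_j$ without losing this property. By $s$ applications of Cauchy--Schwarz, the average is at most $G(\psi(x))^{1/2^s}$ in modulus, where
$$G(w):=\E\prod_{\omega\in\{0,1\}^s}f\Big(w+\sum_j\dot\psi(y_j^{(\omega_j)})\Big)\ge0$$
and the $y_j^{(0)},y_j^{(1)}\sim\mu_j$ are independent. Now sum over $x\in X$, using H\"older's inequality and the bound on the fibres.
\end{proof}

The deep input concerning primes is the following theorem of Kai. For $K=\Q$ it is due to Leng \cite{Leng}.

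\begin{theorem}[Gowers uniformity of prime elements \cite{Kai}]\label{kai}
Fix a non-zero fractional ideal $\fa$ of a number field $K$, and $s\ge2$. If $\exp((\log L)^{1/100})<Q<\exp((\log L)^{1/3})$, then for every $A$,
$$\Big\|\Big(\Lambda^\fa-c_K\prod_{p<Q}\Lambda_p^\fa\Big)_{\le L}\Big\|_{U^s}\ll_A(\log L)^{-A}.$$
\end{theorem}

\begin{remark}
The case $\fa=\OO_K$ is displayed as \cite[Theorem 2.2]{Kai}, and the body of that paper works with general fractional ideals. For fields of class number one, and so for Theorems \ref{main} and \ref{poly}, we need only the case $\fa=\OO_K$.
\end{remark}

In Section \ref{sieve-sec} we adapt this theorem to our model $\nu$, and also approximate $\nu$ itself.

\begin{proposition}[Properties of the model]\label{model}
Fix $\fa$, an integer $s\ge2$, and a list $\vv$ of $s$ directions in $\fa$.
\begin{itemize}
\item[(i)] The norm $\|(\Lambda-\nu)^\fa_{\le L}\|_{U^s}$ is negligible for $N^{1/2}\le L\ll N$.
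\item[(ii)] For $1\le W\le\LL^{O(1)}$ there is a real-valued linear combination $\nu^\sharp$ of additive characters of $\fa$, whose coefficients have total modulus $O(W^{O(1)})$, such that
$$\|(\nu^\fa-\nu^\sharp)_{\le N}\|_{\vv,H}^{2^s}\ll W^{-1/2}\qquad\text{for }N\LL^{-O(1)}\le H\le3N.$$
\end{itemize}
\end{proposition}

The main new ingredient is that, in a quadratic field, $\nu$ approximates $\Lambda$ in the box norms as well, apart from a term which a sieve can bound.

\begin{theorem}[Structure theorem]\label{structure}
Fix a non-zero fractional ideal $\fa$ of a quadratic field, a list $\vv$ of directions in $\fa$, and $A>0$. Then
$$(\Lambda-\nu)^\fa_{\le N}=f_\Box+f_{\rm err},$$
where both functions are $O(\LL^6)$ and supported on $\fa_{\le N}$, and the following hold.
\begin{itemize}
\item[(i)] We have $\|f_\Box\|_{\vv,H}\ll\LL^{-A}$ for $N\LL^{-A}\le H\le3N$.
\item[(ii)] We have $|f_{\rm err}|\ll(\theta*\rho)^\fa$. Here $*$ is Dirichlet convolution, and $\theta\ge0$ is supported on ideals of norm at most $N^{3/2}$ with at most two distinct prime factors, and satisfies $\sum_\fm\theta(\fm)/\Nm\fm\ll\log\LL$.
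\end{itemize}
\end{theorem}

Its proof occupies Sections \ref{concat-sec}--\ref{structure-sec}.

\begin{proof}[Proof of Theorem \ref{linear} assuming the results above]
We prove slightly more: \eqref{asym} holds with each $\Lambda^{\fa_j}$ replaced by any $g_j\in\{\Lambda^{\fa_j},\nu^{\fa_j}\}$. Take $\log z=\LL/\log\LL$ and $\eps=1/4$. If every $g_j$ is $\nu^{\fa_j}$, the claim follows from Proposition \ref{corr} and \eqref{local}. It therefore suffices to replace the factors $\Lambda$ by $\nu$ one at a time, at a cost of $O(N^d\mathcal E(N))$ each. We treat the quadratic fields first.

Choose $N'\asymp N$ so that $\psi_j(\Omega\cap\Z^d)\subseteq(\fa_j)_{\le N'}$ for all $j$, and truncate all functions at scale $N'$. Then $g_j=O(\LL)$.

\emph{Quadratic factors.} Let $K_l$ be quadratic. The kernel of $\dot\psi_l$ has corank two, while the other kernels are different and have corank at most two. Hence for every $j\ne l$ there is a vector
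$$u_j\in\ker\dot\psi_j\setminus\ker\dot\psi_l.$$
Adjoin two more vectors outside $\ker\dot\psi_l$, to which we attach the function $b=1$. Let $\vv$ be the list of the images of all these vectors under $\dot\psi_l$. Lemma \ref{gvn}, with $X=\Omega\cap\Z^d$, $\Theta=N^d$ and $\mu_j=u_j[H]$, gives
\begin{equation}\label{control}
\sum_{x\in\Omega\cap\Z^d}e(\xi\cdot x)f(\psi_l(x))\prod_{j\ne l}f_j(\psi_j(x))\ll N^d\LL^t\Big(\|f\|_{\vv,H}+\frac HN\|f\|_\infty\Big)
\end{equation}
for any functions $f_j=O(\LL)$. Apply Theorem \ref{structure} at scale $N'$ with $A=t+7$, and take $H\asymp N\LL^{-A}$. By \eqref{control}, the function $f_\Box$ contributes $O(N^d/\LL)$.

To treat $f_{\rm err}$, put $z_l:=z$. For $j\ne l$, put $z_j:=z$ if $g_j=\nu^{\fa_j}$, and $z_j:=N^{\eps/8}$ otherwise. Then
$$g_j(y)\ll(\log z_j)\prod_{p<z_j}1_{p\nmid\Nm^{\fa_j}(y)},$$
except at $O(N^{\eps/8}\LL^2)$ values $y$ coming from powers of small primes. These exceptions affect a proportion $O(N^{-1/2})$ of the box, and may be ignored. By Proposition \ref{upper}, the rest of the contribution of $f_{\rm err}$ is
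\begin{equation}\label{errbound}
\ll\frac{N^d}{\log z}\sum_\fm\frac{\theta(\fm)}{\Nm\fm}\ll N^d\mathcal E(N).
\end{equation}

\emph{Rational factors.} Now let $K_l=\Q$, and let $J$ be the set of the other rational indices. For a set $I$ of quadratic indices, put
$$S_I(\xi):=N^{-d}\sum_{x\in\Omega\cap\Z^d}e(\xi\cdot x)(\Lambda-\nu)^{\fa_l}(\psi_l(x))\prod_{j\in J}g_j(\psi_j(x))\prod_{j\in I}\nu^{\fa_j}(\psi_j(x)).$$
We show by induction on $|I|$ that $\sup_\xi|S_I(\xi)|$ is negligible, which will finish the proof.

If $I$ is empty, all the kernels involved have corank one and are distinct. So the vectors $u_j$ exist and \eqref{control} applies. Take $H\asymp N\LL^{-A}$ with $A$ arbitrarily large. The box norm is negligible by \eqref{dominate} and Proposition \ref{model}(i).

Otherwise choose $j\in I$, and split $\nu^{\fa_j}=\nu^\sharp+(\nu^{\fa_j}-\nu^\sharp)$ as in Proposition \ref{model}(ii). Applying \eqref{control} at the index $j$ to the second piece, we obtain
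$$\sup_\xi|S_I(\xi)|\ll W^{O(1)}\sup_\xi|S_{I\setminus\{j\}}(\xi)|+\LL^t\Big(W^{-c}+\frac HN\LL W^{O(1)}\Big)$$
for a constant $c>0$. Take $W$ to be an arbitrarily large power of $\LL$, and $N/H$ a much larger one. This closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is a case of Theorem \ref{linear}. The residue $(a,r)=(1,0)$ shows that every $\sigma_p$ is positive, so $\fS>0$.

For (ii), let $G(r)$ be the sum over $a$, and let $G'(r)$ be the same sum with $\nu$ in place of $\Lambda$. The $2k$ maps $a+rv_j$, $a'+rv_j$ on $\Z[i]^2\times\Z$ have distinct kernels. By the mixed form of \eqref{asym} just proved, the sums of $G^2$, $GG'$ and $G'^2$ over $1\le r\le N$ have the same main term. Hence
$$\sum_{1\le r\le N}|G(r)-G'(r)|^2\ll N^5\mathcal E(N).$$
For fixed $r$, Proposition \ref{corr} evaluates $G'(r)/(\pi N^2)$ as $(4/\pi)^k\prod_{p<z}\sigma_p(r)$, with a uniformly negligible error. We have $\sigma_p(r)=1+O(1/p)$ always, and $\sigma_p(r)=1+O(p^{-2})$ if $p\nmid r$. So completing the product costs $O(\LL^{O(1)}/z)$, and the mean square estimate follows.

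Finally, $\fS(r)\gg1$ for admissible $r$, because $n_\fp(r)\le\min(k,\Nm\fp-1)$. Proper prime powers contribute only $O(N\LL^k)$ to $G(r)$. The last assertion now follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
Let $T:=\lfloor N^{1/D}\rfloor$ and $H:=2T^D+1$. In place of \eqref{control} we use the following case of a theorem of Kravitz, Kuca and Leng \cite[Theorem 1.6]{KKL}. Let $f_1,\ldots,f_k$ be bounded by $1$ and supported on $\Z[i]_{\le O(N)}$. If $N\ge(2/\tau)^{O(1)}$ and
$$\Big|\sum_a\E_{r\in[T]}\prod_jf_j(a+P_j(r))\Big|\ge\tau N^2,$$
then $\|f_l\|_{\vv,H}\gg\tau^{O(1)}$ for every $l$. Here $\vv$ lists the leading coefficients of the $P_l-P_j$, $j\ne l$, each a bounded number of times. We may assume that $\vv$ has at least two entries, by Gowers--Cauchy--Schwarz.

Truncate the first factor at scale $N$, which accounts for the range of $a$, and the others at a large constant multiple of $N$. Replace $\Lambda$ by $\nu$ one factor at a time, using Theorem \ref{structure} with $A$ large. By the result just quoted, $f_\Box$ contributes $O(N^2T/\LL)$. For $f_{\rm err}$ in the $l$-th factor, substitute $a\mapsto a-P_l(r)$. Then Proposition \ref{upper} applies with $\eps=1/(4D)$, and as in \eqref{errbound} the contribution is $O(N^2T\mathcal E(N))$. Proposition \ref{corr} gives the main term. Positivity again comes from $(a,r)=(1,0)$.
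\end{proof}

\section{A concatenation estimate}\label{concat-sec}

Our aim in this section is the following bound for box norms with rotating directions.

\begin{proposition}[Rotating the directions]\label{rotate}
For each $s\ge2$ there is a constant $C=C(s)$ with the following property. Fix a list $\vv$ of $s$ directions in a fractional ideal $\fc$ of a quadratic field. Let $0<\eta<1$, and let $M,T\ge\eta^{-2}$ be integers with $\eta^2L\ll MT\ll L$. Let $f:\fc\to[-1,1]$ be supported on $\fc_{\le L}$, with $\|f\|_{U^S}\le\eta^5$ for $2\le S\le C$. Then
$$\E_{m\in\OO_{\le M}}\|f\|_{mv_1[T],\ldots,mv_s[T]}\ll\eta^{1/C}.$$
\end{proposition}

We need two lemmas. The first, together with its proof, is a version of the concatenation theorem of Kuca \cite{Kuca} and Kravitz, Kuca and Leng \cite{KKL}, which quantifies an idea of Tao and Ziegler \cite{TZ}.

\begin{lemma}[Concatenation]\label{concat}
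Let $f:\Gamma\to[-1,1]$ be supported on $\Gamma_{\le L}$. Let $\xi$ be a random variable with finite range, and let $\mu_{1,\xi},\ldots,\mu_{s,\xi}$ be probability measures on $\Gamma_{\le O(L)}$. Then
$$\big(\E\|f\|_{\mu_{1,\xi},\ldots,\mu_{s,\xi}}\big)^{O_s(1)}\ll\E\|f\|_{\pi_1,\ldots,\pi_S},$$
where $s\le S=O_s(1)$, and each random measure $\pi_l$ has the form $\mu_{j,\xi_1}*\cdots*\mu_{j,\xi_4}$ for some $j$ and some four independent copies of $\xi$. Different $\pi_l$ may share copies.
\end{lemma}

\begin{proof}
All box norms here are $O(1)$, so H\"older's inequality lets us pass between their moments with polynomial losses. Write $\mu_j=\mu_{j,\xi}$ and $\mu_j'=\mu_{j,\xi'}$, where $\xi'$ is an independent copy of $\xi$. We first show that
\begin{equation}\label{double}
\big(\E\|f\|_{\mu_1,\ldots,\mu_s}^{2^s}\big)^{2^{2s-1}}\ll\E\|f\|_{\mu_1*\mu_1',\mu_2,\ldots,\mu_s,\mu_2',\ldots,\mu_s'}^{2^{2s-1}}.
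\end{equation}
Cauchy--Schwarz in $x$ removes the factor $f(x)$, and gives
$$\big(\E\|f\|_{\mu_1,\ldots,\mu_s}^{2^s}\big)^2\ll\E\,L^{-n}\sum_x\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f(x+\omega\cdot h)f(x+\omega\cdot h').$$
Given $\xi$ and $\xi'$, the variable $h_1'-h_1$ is distributed as the difference of two independent samples of $\mu_1*\mu_1'$. For $s=1$ this proves \eqref{double}.

For $s\ge2$, fix $\xi,\xi',h_1,h_1'$. What remains is a box inner product in the other $2s-2$ differences, with the function $f(x+h_1)f(x+h_1')$ at the vertex $0$. The functions at the other vertices are bounded by $1$, and may be truncated at scale $O(L)$. By Gowers--Cauchy--Schwarz, this inner product is
$$\ll\|\Delta_{h_1'-h_1}f\|_{\mu_2,\ldots,\mu_s,\mu_2',\ldots,\mu_s'}.$$
Raising to the power $2^{2s-2}$ and averaging gives \eqref{double}. By applying \eqref{double} to derivatives of $f$ and averaging, we may also carry along, unchanged, any further measures which do not depend on $\xi$.

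We now iterate. At each stage we have independent copies $\xi_a$ of $\xi$ and a list of measures. Each measure is either \emph{single}, of the form $\mu_{j,\xi_a}$, or \emph{double}, of the form $\mu_{j,\xi_a}*\mu_{j,\xi_b}$ with $a\ne b$. Let $k_a$ be the number of single measures involving $\xi_a$.

If some $k_a>0$, condition on the other copies and apply \eqref{double} to $\xi_a$, with one of its single measures in the first position. That measure becomes double, the other measures involving $\xi_a$ are duplicated, and the rest are unchanged. So $\xi_a$ is replaced by two copies with $k_a-1$ single measures each, and $\sum_a(2^{k_a}-1)$ drops by one. After $2^s-1$ steps every measure is double.

Finally, run this procedure once more, with the tuple of all the copies in the role of $\xi$. This produces fourfold convolutions.
\end{proof}

\begin{lemma}[Random progressions are spread out]\label{spread}
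Let $r\in\{1,2\}$, $0<\eta<1$, $U\ge1/\eta$ and $V\ge\eta U$. Let $u_1,\ldots,u_4$ be independent random vectors in $\Z^r$ of size $O(U)$, whose laws have atoms $O(U^{-r})$. Let $a_1,\ldots,a_4$ be uniform on an interval of $V$ integers, independently of each other and of the $u_j$. Then, with probability $1-O(\eta)$ over the $u_j$, the conditional law of $\sum_ja_ju_j$ has all atoms $O((\eta UV)^{-r})$.
\end{lemma}

\begin{proof}
Convolution does not increase the largest atom, so we keep only the first $2r$ terms. Consider the lattice $G:=\{a\in\Z^{2r}:\sum_ja_ju_j=0\}$. With probability $1-O(1/U)$ the vectors $u_1,\ldots,u_r$ are linearly independent, and then $G$ has rank $r$.

Let $a\in\Z^{2r}$ be primitive with $\|a\|\le\eta U$. The lattice $a^\perp\cap\Z^{2r}$ has covolume $\asymp\|a\|$, and contains $2r-1$ independent vectors of size $O(\|a\|)$. It therefore has $O(U^{2r-1}/\|a\|)$ points of size $O(U)$. If $a\in G$, all $r$ rows of the matrix $(u_1,\ldots,u_{2r})$ are such points. This has probability
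$$\ll U^{-2r^2}(U^{2r-1}/\|a\|)^r=(U\|a\|)^{-r}.$$
The sum of these probabilities over $a$ is $O(\eta^r)$.

Thus, with probability $1-O(\eta)$, the lattice $G$ has rank $r$ and is $\eta U$-separated. Each of its cosets then meets a cube of side $V$ in $O((V/\eta U)^r)$ points. Dividing by $V^{2r}$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rotate}]
Call a random measure $\mu_\xi$ on $\fc_{\le O(L)}$ \emph{spreading} if, with probability $1-O(\eta)$, the convolution of four independent copies has all atoms $O(\eta^{-8}L^{-2})$. For a list of at least two and at most $2^s$ spreading measures, Lemma \ref{concat} and \eqref{dominate} give
\begin{equation}\label{spreading}
\big(\E\|f\|_{\mu_{1,\xi},\mu_{2,\xi},\ldots}\big)^{O_s(1)}\ll\eta+\eta^{-4}\|f\|_{U^S}\ll\eta,
\end{equation}
provided that $C$ is large enough.

Suppose first that $M\le T$, and take $\xi=m$. The convolution of four copies of $mv_j[T]$ is the law of $v_j\sum_{l=1}^4a_lm_l$, with the $a_l$ uniform in $[T]$. By Lemma \ref{spread} with $r=2$, $U=M$ and $V=T$, the measure $mv_j[T]$ is spreading. So \eqref{spreading} applies.

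Now suppose that $M>T$. In this case we exchange the roles of $m$ and the steps. Let $h_1,\ldots,h_s$ be independent differences of two uniform elements of $[T]$, and put $c_\omega(h):=\sum_j\omega_jh_jv_j$. Then
$$\E_m\|f\|_{mv_1[T],\ldots,mv_s[T]}^{2^s}=\E_h\E_m\,L^{-2}\sum_xf(x)\prod_{\omega\ne0}f(x+mc_\omega(h)).$$
For fixed $h$, the factor indexed by $\omega$ is invariant under the translations $(x,m)\mapsto(x+c_\omega(h)y,m-y)$. Apply Lemma \ref{gvn} on $X=\fc_{\le L}\times\OO_{\le M}$, with $\psi(x,m)=x$ and with these translations for $y$ uniform in $\OO_{\le\eta M}$. Since $MT\ll L$, the last display is
$$\ll\eta+\E_h\|f\|_{(\mu_{\omega,h})_{\omega\ne0}},$$
where $\mu_{\omega,h}$ is the law of $c_\omega(h)y$. By \eqref{spreading} and H\"older's inequality, it remains to show that each $\mu_{\omega,h}$ is spreading.

Identify the group $c_\omega(\Z^s)$ with $\Z^r$, where $r\in\{1,2\}$. The vector $c_\omega(h)$ has size $O(T)$. Its atoms are $O(T^{-r})$, as we see by conditioning on all but $r$ suitable coordinates of $h$. Let $u_1,\ldots,u_4$ be independent copies of it, and let $e_1,e_2$ be the basis of $\OO$. The fourfold convolution is the law of
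$$e_1\sum_la_lu_l+e_2\sum_la_l'u_l,$$
where the $a_l,a_l'$ are independent uniform integers in $[-\eta M,\eta M]$. By Lemma \ref{spread} with $U=T$, with probability $1-O(\eta)$ each of the two sums has atoms $O((\eta^2MT)^{-r})$.

If $r=2$, we condition on the second sum. If $r=1$, the total determines both sums, and they are independent. In either case the atoms of the total are $O((\eta^2MT)^{-2})=O(\eta^{-8}L^{-2})$.
\end{proof}

\section{A Type II estimate}

In this section and the next, $K$ is quadratic, $\vv$ is a list of $s$ directions in $\fa$, and $C$ is the constant of Proposition \ref{rotate}.

\begin{proposition}[Box norms of convolutions]\label{typeII}
Let $\eta=\LL^{-B}$ with $B>0$ fixed, and let $\eta N\le H\le3N$. Let $\alpha,\beta$ be real functions on ideals such that $\alpha$, $\beta$ and $\alpha*\beta$ are $O(\LL^6)$ on ideals of norm $O(N^2)$. Suppose that $\alpha$ is supported on $\eta^{-5}\le\Nm\fm\le\eta^5N$. Suppose also that
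$$\|\beta^\fc_{\le L}\|_{U^S}\le\eta^5\qquad(2\le S\le C,\quad N^{1/2}\le L\le N)$$
for each $\fc=\fa\fb^{-1}$, where $\fb$ runs over the class representatives. Then
$$\|(\alpha*\beta)^\fa_{\le N}\|_{\vv,H}^{2^s}\ll\LL^{O_s(1)}\eta^{1/C},$$
where the exponent $O_s(1)$ does not depend on $B$.
\end{proposition}

\begin{proof}
Put $g:=(\alpha*\beta)^\fa_{\le N}$. The left-hand side is $N^{-2}\sum_xg(x)\mathcal Dg(x)$, where $\mathcal Dg$ is the dual function
$$\mathcal Dg(x):=\E_{h,h'\in[H]^s}\prod_{\omega\ne0}g\Big(x+\sum_j\omega_j(h_j-h_j')v_j\Big).$$
Write each $\fm$ as $m\fb^{-1}$ as in \eqref{balanced}, and put $\fc=\fa\fb^{-1}$. Then $\fm$ divides $x\fa^{-1}$ exactly when $x=my$ with $y\in\fc$, and the quotient is $y\fc^{-1}$. So we must bound
\begin{equation}\label{bilinear}
N^{-2}\sum_\fm\alpha(\fm)\sum_{y\in\fc:\ my\in\fa_{\le N}}\beta^\fc(y)\,\mathcal Dg(my).
\end{equation}
Divide the ideals $\fm$ into $O(\LL)$ groups, in each of which $\fb$ is fixed and $M^2/4<\Nm\fm\le M^2$ for some power of two $M$. Fix a group. For a large integer constant $C_1$, put
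$$L:=C_1N/M,\qquad T:=\lfloor\eta H/M^2\rfloor,\qquad f:=(C_1\LL^6)^{-1}\beta^\fc_{\le L}.$$
By \eqref{balanced}, every $y$ in \eqref{bilinear} lies in $\fc_{\le L}$. The condition on the support of $\alpha$ gives
$$N^{1/2}\le L\le N,\qquad M,T\ge\eta^{-2},\qquad\eta^2L\ll MT\ll\eta L.$$

Fix $m$ and $h'$, and regard the inner expression as a sum over $(y,h)$ in
$$X:=\{y\in\fc:my\in\fa_{\le N}\}\times[H]^s.$$
We have $m\overline m\in\Z$ and $\overline mv_j\in\fa\subseteq\fc$. For $q\in[T]$, consider the translation
$$y\mapsto y+q\overline mv_j,\qquad h_j\mapsto h_j-qm\overline m.$$
It preserves $my+h_jv_j$, and hence every factor of $\mathcal Dg(my)$ with $\omega_j=1$. It moves $y$ by $O(\eta L)$ and $h_j$ by $O(\eta H)$. Let $b_j$ be the product of the factors whose first non-zero coordinate of $\omega$ is the $j$-th, normalized by a power of $\LL$. Lemma \ref{gvn}, with $\psi(y,h)=y$ and $\Theta=L^2H^s$, shows that the inner sum in \eqref{bilinear} is
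$$\ll\LL^{O_s(1)}L^2\big(\|f\|_{\overline mv_1[T],\ldots,\overline mv_s[T]}+\eta\big).$$
Within the group, the $\overline m$ are distinct elements of $\OO_{\le C_1M}$. By positivity we may extend the sum to this whole box. Since $M^2L^2\ll N^2$, the result follows from Proposition \ref{rotate}.
\end{proof}

\section{Chebyshev's identity, and the proof of Theorem \ref{structure}}\label{structure-sec}

Let $R=\LL^{B'}$, with $B'>0$ fixed. Let $\mathcal Q$ consist of one prime ideal above each split rational prime in $[R,2R]$, so that $|\mathcal Q|\gg R/\log R$. Let $\delta$ be the identity for Dirichlet convolution, and put
$$\kappa(\fq):=\frac{\Nm\fq}{|\mathcal Q|}1_{\fq\in\mathcal Q},\qquad\partial:=\delta-\kappa.$$
Then $\kappa\ll\log R$ and $\sum_\fq\kappa(\fq)/\Nm\fq=1$. The functions $\nu$ and $\kappa*\nu$ have disjoint supports. Nevertheless they are close in all our norms, as we show in the next section.

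\begin{proposition}[Approximate invariance of the model]\label{invariance}
For every fixed fractional ideal $\fc$ and every $S\ge2$,
$$\|(\partial*\nu)^\fc_{\le L}\|_{U^S}^{2^S}\ll R^{-1/2}\qquad(N^{1/2}\le L\le N).$$
Similarly $\|(\partial*\nu)^\fa_{\le N}\|_{\vv,H}^{2^s}\ll R^{-1/2}$ for $N\LL^{-O(1)}\le H\le3N$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{structure} assuming Propositions \ref{model} and \ref{invariance}]
Choose $B$ large in terms of $A$ and $s$, and then $B'$ large in terms of $B$ and $s$. Put $\eta:=\LL^{-B}$ and $Y:=N/R^2$. Only ideals of norm at most $C_2N^2$ will matter, for some constant $C_2$.

Let $\lambda:=\Lambda\rho$ and $E:=\lambda-\nu$. In any of our boxes, $\Lambda-\lambda$ is $O(\LL)$ and is supported on $O(z\LL^2)$ points. By \eqref{trivial} all its norms are negligible, and we place it in $f_\Box$. It remains to decompose $E$. By Proposition \ref{model}(i), the Gowers norms of $E$ are negligible at all scales $N^{1/2}\le L\le N$.

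Write $\rho=\delta+\rho_0+\rho_1$ and $\lambda=\lambda_0+\lambda_1$. The subscript $0$ denotes restriction to norms in $(1,Y]$, and the subscript $1$ denotes restriction to norms above $Y$. Since $\rho$ is completely multiplicative, Chebyshev's identity $\log\Nm=\Lambda*1$ gives
$$\rho\log\Nm=\lambda*\rho=\lambda+\rho_0*\lambda+\lambda_0*\rho_1+\lambda_1*\rho_1.$$
Substitute $\lambda=E+c_z\rho$ in the first two terms on the right, and $\rho_1=\rho-\delta-\rho_0$ in the third. We obtain
\begin{equation}\label{cheb}
E=(2\LL-c_z)\rho-\rho_0*E-\gamma*\rho+\Xi,
\end{equation}
where
$$\gamma:=c_z\rho_0+\lambda_0,\qquad\Xi:=(\log\Nm-2\LL)\rho+\lambda_0*(\delta+\rho_0)-\lambda_1*\rho_1.$$
The term $\gamma*\rho$ is the Type I sum mentioned in the introduction. We now write $E=\kappa*E+\partial*E$, and insert \eqref{cheb} into the last term only:
\begin{equation}\label{key}
E=\kappa*E-(\partial*\rho_0)*E-\gamma*(\partial*\rho)+(2\LL-c_z)\,\partial*\rho+\partial*\Xi.
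\end{equation}

We first check sizes. A rough ideal of norm $O(N^2)$ has at most $4\log\LL+1$ prime factors, and so has $O(\LL^3)$ divisors. Hence the convolution of two $O(\LL)$ functions supported on rough ideals is $O(\LL^5)$. When a function supported on rough ideals is convolved with $\kappa$, at most one term is non-zero, because $2R<z$. So every term of \eqref{key}, and every factor displayed there, is $O(\LL^6)$.

The first three terms of \eqref{key} have the form $\alpha*\beta$, with
$$(\alpha,\beta)=(\kappa,E),\qquad(\partial*\rho_0,E),\qquad(\gamma,\partial*\rho).$$
Each $\alpha$ is supported on norms in $[R,2N/R]\subseteq[\eta^{-5},\eta^5N]$. Each $\beta$ satisfies the Gowers norm hypothesis of Proposition \ref{typeII}. For $E$ this was noted above, and for $\partial*\rho=c_z^{-1}\partial*\nu$ it follows from Proposition \ref{invariance}, since $B'$ is large. As $B$ is large, these three terms have $\|\cdot\|_{\vv,H}$ norm $O(\LL^{-A})$ on $\fa_{\le N}$. So does the fourth term, by the second part of Proposition \ref{invariance}. We place all four in $f_\Box$.

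Finally, split $\Xi=\Xi'+\Xi''$, where $\Xi'$ is the restriction to norms at most $Y^2$. The function $\partial*\Xi'$ is supported on norms at most $2N^2/R^3$, and hence on $O(\LL N^2/R^3)$ points of $\fa_{\le N}$. By \eqref{trivial} it too can be placed in $f_\Box$. Put $f_{\rm err}:=(\partial*\Xi'')^\fa_{\le N}$.

On norms in $(Y^2,C_2N^2]$, the term $\lambda_0*(\delta+\rho_0)$ vanishes and $\log\Nm-2\LL\ll\log\LL$. In the same range $\lambda_1*\rho_1\le\lambda_2*\rho$, where $\lambda_2$ is the restriction of $\Lambda$ to norms in $(Y,C_2N^2/Y]$. Therefore $|f_{\rm err}|\ll(\theta*\rho)^\fa$, with
$$\theta:=(\delta+\kappa)*\big((\log\LL)\delta+\lambda_2\big).$$
This function is supported on ideals of norm $O(NR^3)$ with at most two distinct prime factors. By Mertens' theorem,
$$\sum_\fm\frac{\theta(\fm)}{\Nm\fm}\ll\log\LL+\log(C_2N^2/Y^2)\ll\log\LL.\qedhere$$
\end{proof}

\section{Proofs of the sieve estimates}\label{sieve-sec}

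It remains to prove Propositions \ref{corr}, \ref{upper}, \ref{model} and \ref{invariance}. Our treatment of the Cram\'er model follows that of Tao and Ter\"av\"ainen \cite[\S5]{TT}.

We use the fundamental lemma in the following form \cite[Chapters 18, 19]{Kou}. Suppose that from a finite set we remove a subset for each prime in some set of primes below $y$. Suppose that, for each squarefree product $\ell$ of these primes, the subsets with $p\mid\ell$ have $g(\ell)Z+r_\ell$ common elements, where $g$ is multiplicative and $0\le g(p)\le\min(1/2,O(1/p))$. Then for $u\ge2$ the number of surviving elements is
$$(1+O(u^{-u/2}))\,Z\prod_p(1-g(p))+O\Big(\sum_{\ell\le y^u}|r_\ell|\Big).$$

\begin{proof}[Proof of Proposition \ref{corr}]
By linearity we may assume that each sieve weight has a single term. Let $q\le\LL^{O(1)}$ be the product of the periods of the functions $w$ and of all primes below a large constant. Fix a class of $x$ modulo $q$. On this class, the functions $w$ and the conditions at the primes $p\mid q$ are constant. Each other prime $p<z$ removes a union of sets $A_{j,p}$, of density $g(p)\le2t/p$.

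We count lattice points of the convex set $\Omega$ in each class modulo $q\ell$. For $\ell\le N^{\eps/4}$ this gives the hypothesis of the fundamental lemma, with $Z=q^{-d}\vol(\Omega)$ and $r_\ell\ll\ell N^{-\eps}\vol(\mathcal B)$. Take $y=z$ and $z^u=N^{\eps/4}$. Then $u\gg\log\LL$, so $u^{-u/2}$ is negligible, and the remainders total $O(N^{-\eps/2}\vol(\mathcal B))$. By the Chinese remainder theorem, the main terms for the $q^d$ classes add up to $\mathbb M(F)\vol(\Omega)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
The set $\psi_l^{-1}(\fm\fa_l)$, if non-empty, is a coset of the lattice $G:=\dot\psi_l^{-1}(\fm\fa_l)$. This lattice has index $\gg\Nm\fm$ and contains $(\Nm\fm)\Z^d$. By \eqref{balanced}, the ideal $\fm\fa_l$ has a basis of size $O(N^{3/4})$. Lift bounded multiples of this basis, and adjoin a basis of $\ker\dot\psi_l$. We see that $G$ has a fundamental domain of width $O(N^{3/4})$ in the variables on which $\psi_l$ depends, and of width $1$ in the others.

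Put $Z:=\vol(\mathcal B)/[\Z^d:G]$. For $\ell\le N^{\eps/4}$, each coset of $\ell G$ has $Z\ell^{-d}(1+O(\ell N^{-\eps}))$ points in $\mathcal B$. If $\ell$ is coprime to $\Nm\fm$, the map $G/\ell G\to(\Z/\ell\Z)^d$ is a bijection. We may thus sieve by the primes $p\nmid\Nm\fm$ above a large constant, with $r_\ell\ll\ell N^{-\eps}Z$. By non-degeneracy,
$$1-g(p)=(1+O(p^{-2}))\prod_{j:\ z_j>p}\phi_p(K_j).$$
The claim follows from the fundamental lemma with $y=N^{\eps/8}$ and $u=2$, together with Mertens' theorem. Only boundedly many primes have been omitted, and they cost a bounded factor.
\end{proof}

The two remaining proofs share a reduction. Let $f$ be a sieve weight on a fractional ideal, and consider any one of the norms in Propositions \ref{model} and \ref{invariance}. Denote its order by $s$. The $2^s$-th power of this norm of the truncation of $f$ is a normalized sum, over a convex set, of $\prod_\omega f\circ\psi_\omega$, where
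$$\psi_\omega=x+\omega\cdot h\qquad\text{or}\qquad\psi_\omega=x+\sum_j\omega_j(h_j-h_j')v_j\qquad(\omega\in\{0,1\}^s).$$
These maps are surjective and have distinct kernels, so they form a non-degenerate system by Lemma \ref{are-nondeg}. The normalizing factor is comparable to the volume of a box which contains the convex set and has sides at least $N^{1/4}$. By Proposition \ref{corr}, up to a negligible error it suffices to bound
\begin{equation}\label{mean}
\mathbb M\Big(\prod_\omega f\circ\psi_\omega\Big).
\end{equation}
Below, $\fS$ is the singular series \eqref{series} of this system.

\begin{proof}[Proof of Proposition \ref{model}]
For (i), let $Q:=\exp(\LL^{1/10})$. By Theorem \ref{kai} it is enough to treat $f=\nu^\fa-c_K\prod_{p<Q}\Lambda_p^\fa$. Expand \eqref{mean} into $2^{2^s}$ signed terms. By \eqref{local}, applied to subsystems, each term is $\fS+O(1/Q)$. The main terms cancel, and $1/Q$ is negligible.

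For (ii) we truncate the Ramanujan expansion, as Heath-Brown \cite{HB} does over $\Z$. We have
$$\nu^\fa=c_K\sum_q\prod_{p\mid q}(\Lambda_p^\fa-1),$$
where $q$ runs over the squarefree products of primes below $z$. Let $\nu^\sharp$ be the sum of the terms with $q\le W$. It is a sieve weight, and Fourier expansion modulo each $q$ shows that it has the required form.

With $f=\nu^\fa-\nu^\sharp$, the mean \eqref{mean} equals
$$c_K^{2^s}\sum_{(q_\omega):\ \text{all }q_\omega>W}\ \prod_p\mathbb M\Big(\prod_{\omega:\ p\mid q_\omega}(\Lambda_p^\fa\circ\psi_\omega-1)\Big).$$
The factor at $p$ vanishes if $p$ divides exactly one $q_\omega$. If $p$ divides at least two of them, it is $O(p^{-2})$, by non-degeneracy and the bound $|\Lambda_p^\fa\circ\psi_\omega-1|\ll p^{-1}+1_{A_{\omega,p}}$. Grouping the terms by the least common multiple $q$ of the $q_\omega$, we obtain the bound $\sum_{q>W}q^{-2+o(1)}\ll W^{-1/2}$.
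\end{proof}

\begin{proof}[Proof of Proposition \ref{invariance}]
We write $\fc$ for the fractional ideal in either assertion. For $\fq\in\mathcal Q$ of norm $q$, put
$$w_\fq(x):=q\,\phi_q^{-1}\,1_{x\in\fq\fc}\,1_{q^2\nmid\Nm^\fc(x)}.$$
This function is periodic modulo $q^2\fc$ and has mean one. It is $O(q)$, and it vanishes unless $q\mid\Nm^\fc(x)$. From the definitions,
$$(\kappa*\nu)^\fc=c_K\,\E_{\fq\in\mathcal Q}\,w_\fq\prod_{p<z,\ p\ne q}\Lambda_p^\fc.$$
In particular $f=(\partial*\nu)^\fc$ is a sieve weight.

Expand \eqref{mean} into signed terms, indexed by the set $V$ of vertices which carry $\kappa*\nu$. It suffices to show that each term is $\fS+O(R^{-1/2})$. Such a term is an average of Euler products, over independent choices of $\fq_\omega\in\mathcal Q$ for $\omega\in V$. At a prime $p<z$ which has not been chosen, the local factor is $\sigma_p$.

Suppose that $q$ is chosen at exactly one vertex $\omega$. The factors at the other vertices equal $1+O(1/q)$ outside the sets $A_{\omega',q}$. These sets meet the support of $w_\fq\circ\psi_\omega$ in density $O(q^{-2})$. So the local factor is $1+O(1/R)$. By \eqref{local}, the Euler product is therefore $\fS+O(1/R)$ whenever the $\fq_\omega$ are distinct.

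If $q$ is chosen at $a\ge2$ vertices, the local factor is $O(R^{a-2})$, again by non-degeneracy. On the other hand, $a$ given vertices make the same choice with probability $|\mathcal Q|^{1-a}\ll(R/\log R)^{1-a}$. For disjoint sets of vertices these events are independent. Summing over the partitions of $V$ with at least one block of size two or more, we see that the choices with a repetition contribute $O((\log R)^{2^s}/R)$. This completes the proof of the proposition, and hence of Theorems \ref{main}, \ref{linear} and \ref{poly}.
\end{proof}

\section{Discussion}

Every error in the argument can be made smaller than any fixed power of $1/\log N$, except that arising from $\Xi$ in \eqref{cheb}. Its essential part is $\lambda_1*\rho_1$, in which both factors have norm $N\LL^{O(1)}$. For such a factor $m$, a segment of length $N$ typically contains too few multiples of $m$ for the translations in Proposition \ref{typeII}. The same range limits the error term in \cite{GS}.

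We have not obtained the asymptotic number of constellations in fields of degree $n\ge3$, where they exist by \cite{KMMSY}. The translations in Proposition \ref{typeII} still require $\Nm\fm$ to be smaller than $N$, whereas Chebyshev's identity now produces shorter factors of norm up to $N^{n/2}$. A new idea seems to be needed for the range in between.

\end{document}
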